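\documentclass{amsart}
\usepackage{fullpage,amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tb}{\hat{\mathbb{T}}^b}
\newcommand{\tj}{\mathsf{j}}
\newcommand{\ts}{\mathsf{s}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mc}{mc}

\begin{document}
\title{The regular tree is not the worst case for strong spatial mixing in multi-spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper settles whether strong spatial mixing on the regular tree implies strong spatial mixing on all graphs of the same maximum degree. It does not, already for three spins. For every degree at least seven we give a monotone three-spin system that has exponential strong spatial mixing on the regular tree and all its subtrees, but has several Gibbs measures on a vertex-transitive graph of that degree. Its antiferromagnetic version has a partition function that is hard to approximate. With more spins, mixing can hold at any prescribed exponential rate on every tree, while uniqueness fails on a graph of maximum degree three. The implication becomes true if mixing on the tree is assumed for all vertex potentials, and we determine exactly when that assumption holds.
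\end{abstract}

\maketitle

\section{Introduction}

We show that a multi-spin system can have strong spatial mixing on all trees and still have a phase transition on a graph of bounded degree. With two spins this cannot happen: the tree of self-avoiding walks of Weitz \cite{wei06} transfers strong spatial mixing from the trees of a given maximum degree to all graphs of that maximum degree. Computation trees for more spins were constructed in \cite{gak07,nt07}. Nair and Tetali \cite{nt07} used theirs to prove the transfer under a stronger hypothesis, {\em very strong spatial mixing}, in which the tree carries additional coupling lines.

The reason to want the ordinary hypothesis is practical. Mixing on trees can be studied through the belief propagation recursion, and is often known in a much wider range than mixing on graphs. For $q$-colorings of trees of maximum degree $D$ it holds when $q\ge D+3$ \cite{clmm23}, and a general transfer theorem would extend this to all graphs.

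Mossel conjectured that some form of strong spatial mixing on the tree should suffice (see \cite{nt07}). Sly \cite{sly08} showed that {\em uniqueness} does not transfer, using a system with at least $91$ spins and degree at least $91$. He pointed out that his system does not settle the matter for strong spatial mixing, and stated this as an open problem. He also asked whether uniqueness transfers for monotone systems. More recently Liu, Mani and Pernice \cite{lmp24} ruled out a natural class of Weitz-style reductions for certain interaction matrices with at least two positive eigenvalues. Their theorem excludes a method of proof, and leaves open both the implication itself and the antiferromagnetic case.

We answer both questions of Sly in the negative. Theorem \ref{th:three} does so with three spins, the smallest possible number, on graphs of any prescribed girth. Theorem \ref{th:cubic} needs only maximum degree three, and shows that no exponential rate of decay on trees is fast enough. Theorem \ref{th:fields} gives a form of Mossel's conjecture that is true and involves no coupling lines; it completes a result of Li and Yang \cite{ly26}. The second part of the paper concerns counting. For antiferromagnetic systems, tractability on general graphs has been thought to go together with strong spatial mixing on trees (see the discussion of prior work in \cite{lmp24}). Theorem \ref{th:hard} shows that this fails for three spins, unless $\mathrm{NP}=\mathrm{RP}$.

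The next section fixes notation and recalls the recursion for marginal probabilities.

\section{Preliminaries}

A spin system consists of a finite set $X$ of spins, a symmetric interaction matrix $\Phi(\cdot,\cdot)>0$ and a potential $\phi(\cdot)>0$. On a finite graph $G=(V,E)$ its partition function is
\[ Z_G=\sum_{\vec x\in X^V}\ \prod_{uv\in E}\Phi(x_u,x_v)\prod_{v\in V}\phi(x_v). \]
Only in \eqref{eq:rec} and in Section \ref{sse:fields} does the system come with potentials $\phi_v$ that vary with the vertex. These may be any nonnegative functions that are not identically zero.

All graphs are locally finite. A boundary condition $\sigma_\Lambda$ assigns spins to a set $\Lambda\subseteq V$ of {\em frozen} vertices and leaves finitely many vertices {\em free}. The free spins then have a law $p_G^{\sigma_\Lambda}$, proportional to the product of all factors that involve a free vertex. A Gibbs measure on an infinite graph is a probability measure with these conditional laws. If it is unique, then the marginal at a vertex has the same limit along all sequences of boundary conditions that recede to infinity.

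\subsection{Computation of marginal probabilities}

Let $v$ be free, with neighbors $u_1,\dots,u_d$, and let $x,x'$ lie in the support of $\phi_v$. Delete $v$, multiply the potentials at $u_1,\dots,u_{i-1}$ by $\Phi(x,\cdot)$, and multiply those at $u_{i+1},\dots,u_d$ by $\Phi(x',\cdot)$. Let $\nu_i$ be the resulting marginal at $u_i$, which is a point mass if $u_i$ is frozen. Changing $x'$ to $x$ on one edge at a time gives the telescoping product
\begin{equation}\label{eq:rec}
\frac{p_G^{\sigma_\Lambda}(v=x)}{p_G^{\sigma_\Lambda}(v=x')}
=\frac{\phi_v(x)}{\phi_v(x')}\prod_{i=1}^d
\frac{\sum_z\Phi(x,z)\nu_i(z)}{\sum_z\Phi(x',z)\nu_i(z)} .
\end{equation}
This is the recursion of \cite{nt07}, with $x'$ as the reference spin. If $vu_i$ is a cut edge, then $\nu_i$ is just the marginal of $u_i$ in its own component after the edge is removed. That component then acts on $v$ through the factor $\sum_z\Phi(\cdot,z)\nu_i(z)$.

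\section{Spatial mixing on trees and on graphs}

Let $\Tb$ denote the infinite regular tree of degree $b+1$.

\begin{definition}
Let $\delta(\ell)\to0$ as $\ell\to\infty$. A spin system on $G$ has {\em strong spatial mixing} with rate $\delta$ if
\[ |p_G^{\sigma_\Lambda}(v=x)-p_G^{\tau_\Lambda}(v=x)|\le\delta(\dist(v,\Delta)) \]
for all boundary conditions $\sigma_\Lambda,\tau_\Lambda$, all free $v$ and all $x\in X$. Here $\Delta\subseteq\Lambda$ is the set on which $\sigma_\Lambda$ and $\tau_\Lambda$ disagree.
\end{definition}

Strong spatial mixing implies that the Gibbs measure is unique. Even for two spins, it can hold on $\Tb$ and fail on a subtree \cite{lly13}. Nair and Tetali pass to subtrees by assuming that $\Phi$ is {\em positively alignable}, meaning that the all-ones vector is a nonnegative combination of its columns. Our examples mix on all subtrees, so the failure on graphs is caused by cycles. We treat three settings in turn:
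\begin{itemize}
\item[$(i)$] positively alignable interactions with three spins;
\item[$(ii)$] general interactions, on graphs of maximum degree three;
\item[$(iii)$] interactions that mix on $\Tb$ whatever the vertex potentials.
\end{itemize}

\subsection{Positively alignable interactions with three spins}

For $p,\varepsilon\in(0,1)$ consider
\begin{equation}\label{eq:model}
X=\{-1,0,1\},\qquad \Phi(x,y)=1+\varepsilon xy,\qquad \phi(0)=1-p,\quad\phi(\pm1)=p/2,
\end{equation}
and put $\theta=\varepsilon p$. This is a special case of the Blume--Emery--Griffiths model \cite{beg71}. It is positively alignable because $\Phi(\cdot,0)=1$. It is monotone because $\Phi(x,y)\Phi(x',y')-\Phi(x,y')\Phi(x',y)=\varepsilon(x-x')(y-y')$.

For $k\ge3$, construct $G_{b,k}$ from the infinite regular tree of degree $k(b-1)$ as follows. Replace each vertex by a $k$-cycle, called a {\em block}, and attach $b-1$ of the tree edges, called {\em bridges}, to each vertex of the cycle. The graph $G_{b,k}$ is $(b+1)$-regular and vertex-transitive, and has girth $k$.

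\begin{theorem}\label{th:three}
For all $b\ge6$ and $k\ge3$ there are rational $p,\varepsilon\in(0,1)$ and constants $C$ and $\gamma<1$ such that the system \eqref{eq:model}
\begin{itemize}
\item[(a)] has strong spatial mixing with rate $C\gamma^\ell$ on $\Tb$ and on all its subtrees;
\item[(b)] has more than one Gibbs measure on $G_{b,k}$.
\end{itemize}
\end{theorem}

\begin{rem}
We work near $p=p_0:=\frac{b-2}{3b}$ and $\theta=1/b$, the tricritical point of the model on the tree. At this point $G_{b,k}$ turns out to be exactly critical as well. Lowering $p$ by $\eta$ helps the graph to order by an amount linear in $\eta$, but helps trees only by $O(\eta^2)$. The following inequality makes the last statement uniform over all boundary conditions.
\end{rem}

For $y\in[-1,1]^b$ write
\[ \bar y=\frac1b\sum_i y_i,\quad A=\prod_i(1+y_i),\quad B=\prod_i(1-y_i),\quad S=\frac{A-B}2,\quad U=\frac{A+B}2-1 . \]

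\begin{lemma}\label{lem:ineq}
For $b\ge 6$ there is $c=c(b)>0$ such that, on $[-1,1]^b$,
\[ R(y):=b\bar y(A-B)-3(A+B-2)+(b-3)(1-AB)\ \ge\ cS^4 . \]
\end{lemma}

\begin{proof}
Both sides are unchanged under $y\mapsto-y$, so assume $A\ge B$. The case $A=0$ is immediate. Otherwise put $u=A^{1/b}-1$. The arithmetic-geometric mean inequality gives $\bar y\ge u$ and $B\le(1-\bar y)^b\le(1-u)^b$.

Suppose $A\le1$. Since $b\bar y\ge bu\ge\log A$, we have $b\bar y(A-B)\ge A\log A\ge A-1$. Hence $R\ge2(1-A)+3(1-B)\ge6S\ge S^4$.

Suppose $A>1$, so that $0<u\le1$, and let $B_0=(1-u)^b$. Replace $\bar y$ by $u$ in $R$. This does not increase $R$, and the result is affine in $B$ with slope at most $-3$. Therefore
\[ R(y)\ge R(u,\dots,u)+3(B_0-B). \]
By the binomial theorem,
\[ R(u,\dots,u)=\sum_{j\ge2\text{ even}}\Big[2b\binom b{j-1}-6\binom bj\Big]u^j+(b-3)\big(1-(1-u^2)^b\big). \]
The bracket equals $-b(b-3)$ for $j=2$. It is nonnegative for $j\ge4$, because $\binom bj\le\frac bj\binom b{j-1}$. Also $1-(1-u^2)^b\ge bu^2-\binom b2u^4$. The quadratic terms cancel, and
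\[ R(u,\dots,u)\ge\Big[2b\binom b3-6\binom b4-(b-3)\binom b2\Big]u^4=\frac{b(b+1)}6\binom b2u^4 . \]
Thus $R\ge u^4+(B_0-B)$. The lemma follows, since $0\le S\le2^bu+(B_0-B)/2$ and $0\le B_0-B\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:three}]
For a small rational $\zeta>0$ set
\[ p=p_0-\zeta^2,\qquad \theta=(1-\zeta^3)/b,\qquad\varepsilon=\theta/p . \]
As $b\ge6$ we have $p_0>1/b$. So $p>1/b$ and $\varepsilon<1$ for small $\zeta$. Implied constants below depend only on $b$ and $k$.

(a) Root the tree at $v$. The subtree of a vertex $u\ne v$ acts on its parent through the factor $1+y_ux$. The {\em message} $y_u\in[-\varepsilon,\varepsilon]$ is $\varepsilon$ times the mean spin of $u$ in its subtree. A missing child is equivalent to the message $0$. Hence a free vertex $u\neq v$ whose children send $y_1,\dots,y_b$ sends
\[ F(y)=\theta S/N,\qquad\text{where } N=1+pU . \]
Use the coordinates $h_i=\artanh y_i$. Then $\partial A/\partial h_i=(1-y_i)A$ and $\partial B/\partial h_i=-(1+y_i)B$. Together with $(1+U)^2-S^2=AB$ this gives
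\[ \frac{\partial\artanh F}{\partial h_i}=\theta\,\frac{(1-p)(1+U-y_iS)+pAB}{N^2-\theta^2S^2}, \]
which is positive since $|S|\le1+U$. Put
\[ P=(1-p)(1+U-\bar yS)+pAB,\qquad D=N^2-S^2/b^2 . \]
From $p>1/b$ we get $N-|S|/b\ge1-p$, so $D\ge(1-p)^2\ge4/9$. As $\theta<1/b$, the sum of the $b$ partial derivatives is at most $b\theta P/D$. Expanding,
\begin{equation}\label{eq:DP}
\frac{D-P}{1-p}=\bar yS-U-pU^2+\frac{p-b^{-2}}{1-p}\,S^2 .
\end{equation}
At $p=p_0$ the coefficient of $S^2$ is $\frac{b-3}{2b}$. Substituting $S^2=2U+U^2+1-AB$ shows that the right side of \eqref{eq:DP} at $p=p_0$ equals
\[ \frac{R(y)}{2b}+\frac{b-5}{6b}\,U^2 . \]
So by Lemma \ref{lem:ineq}, at $p=p_0-\zeta^2$ the right side is at least $\frac c{2b}S^4-O(\zeta^2)S^2\ge-O(\zeta^4)$. Consequently, for small $\zeta$ there is $\gamma<1$ with
\begin{equation}\label{eq:contr}
\sum_i\Big|\frac{\partial\artanh F}{\partial h_i}\Big|\le(1-\zeta^3)(1+O(\zeta^4))\le\gamma
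\qquad\text{on }[-\varepsilon,\varepsilon]^b .
\end{equation}

Now take two boundary conditions with $\dist(v,\Delta)=\ell$, and compare the two values of $\artanh y_u$. At depth $\ell$ they differ by at most $2\artanh\varepsilon$. At a frozen vertex of smaller depth they agree. At a free vertex, by \eqref{eq:contr}, they differ by at most $\gamma$ times the largest difference at a child. So at the neighbors of $v$ they differ by at most $2\gamma^{\ell-1}\artanh\varepsilon$. The marginal at $v$ is a Lipschitz function of these at most $b+1$ values, which proves (a).

(b) Label a block $0,\dots,k-1$. Let $f(y)$ be the message that it sends through one bridge at the vertex $0$ when it receives $y$ through all its other bridges. Let $\langle\cdot\rangle$ denote expectation on the isolated cycle. The odd moments of $\phi$ vanish, and its even moments of positive order equal $p$. Expanding $\prod_j(1+\varepsilon x_jx_{j+1})$ over subsets of edges therefore gives
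\[ \langle x_0^2\rangle=\frac{p+\theta^k}{1+\theta^k},\qquad
\langle x_0x_j\rangle=\frac{p(\theta^j+\theta^{k-j})}{1+\theta^k}\quad(0<j<k). \]
The vertex $0$ receives $b-2$ messages and every other vertex receives $b-1$. So $f(0)=0$ and
\[ f'(0)=\frac{\theta}{1+\theta^k}\Big[(b-2)\Big(1+\frac{\theta^k}p\Big)+2(b-1)\sum_{j=1}^{k-1}\theta^j\Big]. \]
At $(p,\theta)=(p_0,1/b)$ the bracket is $(b-2)+3b\theta^k+(2-2b\theta^k)=b(1+\theta^k)$, so the expression equals $1$. Its partial derivative in $p$, with $\theta$ fixed, is negative. For our parameters we thus have $f'(0)=1+c'\zeta^2+O(\zeta^3)$ with $c'>0$. This exceeds $1$ for small $\zeta$. Since $f(\varepsilon)<\varepsilon$, there is a fixed point $y^*\in(0,\varepsilon)$.

On each finite connected union of blocks, insert a factor $1+y^*x$ for every bridge that leaves it. The equation $f(y^*)=y^*$ says that these measures are consistent, so they extend to a Gibbs measure on $G_{b,k}$. Under it each spin has a law proportional to $\nu(x)(1+y^*x)$, where $\nu$ has mean $y^*/\varepsilon$. Each spin therefore has positive mean, and reversing all signs gives a different Gibbs measure.
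\end{proof}

\begin{rem}\label{rem:anti}
On a bipartite graph, reversing the spins on one side turns $1+\varepsilon xy$ into $1-\varepsilon xy$. So for even $k$ the theorem also holds for the matrix $1-\varepsilon xy$. This matrix has exactly one positive eigenvalue, so it is antiferromagnetic in the sense used in \cite{lmp24}. Splitting the spin $0$ into identical copies gives examples with any number $q\ge3$ of spins.
\end{rem}

If positive alignability is not required, the bound on the degree of the tree can be dropped.

\begin{coro}
There is a monotone three-spin system that has strong spatial mixing, with a common exponential rate, on all trees, and has more than one Gibbs measure on the $7$-regular graph $G_{6,3}$.
\end{coro}

\begin{proof}
Take $b=6$ and $k=3$ above. Replace $\Phi(x,y)$ by $M^{x+y}\Phi(x,y)$ and $\phi(x)$ by $M^{-7x}\phi(x)$. This is the system \eqref{eq:model} with an extra factor $M^{(d-7)x}$ at each vertex of degree $d$, so nothing changes on $G_{6,3}$. In a tree, consider a free vertex of degree $d\ne7$. Whatever messages it receives, its law puts mass at most $C_1^dM^{-|d-7|}$ off the spin $\mathrm{sign}(d-7)$, with $C_1$ independent of $d$ and $M$. The derivatives of this law in the $h_i$ are covariances of bounded functions. Their absolute values therefore sum to $O(dC_1^dM^{-|d-7|})$, which tends to $0$ as $M\to\infty$, uniformly in $d\neq7$. For large $M$ the proof of (a) thus applies to all trees.
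\end{proof}

\subsection{General interactions}\label{sse:cubic}

The decay in Theorem \ref{th:three} is slow, and one might hope that fast decay on trees does transfer. For a cubic graph $H$, let $H^\sharp$ be obtained by replacing each vertex by a hexagon, with the three edges of $H$ (again called bridges) attached to alternate vertices of the hexagon. This graph has maximum degree three.

\begin{theorem}\label{th:cubic}
For every $\vartheta\in(0,1)$ there is a spin system that has strong spatial mixing with rate $\vartheta^{\ell-15}$ on all trees, and has more than one Gibbs measure on $(\hat{\mathbb T}^2)^\sharp$.
\end{theorem}

Fix an integer $J\ge100$. We will choose a large integer $t$, and then a large integer $M$. Let $m=t^{12}$ and
\[ X=\{\tj_0,\dots,\tj_m\}\cup\{\ts_0,\dots,\ts_m\}\cup\{*\}. \]
Each spin has a {\em type} $\tj$, $\ts$ or $*$. Its subscript is its {\em color}, and $*$ has color $0$. Define
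\[ \phi(x)=M^{\alpha(x)}\psi(x),\qquad\Phi(x,y)=M^{\beta(x)+\beta(y)+2\chi(x,y)}\Psi(x,y) \]
as follows.
\begin{itemize}
\item $(\alpha,\beta)$ is $(0,0)$ for type $\tj$, $(35,-14)$ for type $\ts$, and $(-23,6)$ for type $*$.
\item $\chi(x,y)=1$ if the two types are $\ts$ and $*$, and $\chi(x,y)=0$ otherwise.
\item $\psi(x)=1$ if $x$ has color $0$, and $\psi(x)=t^{-13}$ otherwise.
\item $\Psi$ is symmetric, with $\Psi(\tj_i,\ts_i)=t^{11}$ and $\Psi(\tj_0,\tj_i)=J$ for $i\ge1$. Its other entries are $1$.
\end{itemize}
The powers of $M$ make the graph dictate the types. The powers of $t$ make a monochromatic hexagon likely, while a monochromatic path is unlikely unless it is short and both its ends are held fixed.

\begin{lemma}\label{lem:local}
Let $\eta>0$. If $t$ and then $M$ are large enough, the following holds for every tree, every boundary condition and every free vertex $u$ of degree $d\ge1$. There is a spin $\xi(u)$, determined by the tree and by the boundary condition within distance $7$ of $u$, such that $\Pr(x_u\ne\xi(u))\le\eta^d$.
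\end{lemma}

\begin{proof}
{\em Types.} Condition on all spins except $x_u$, and let $n_\ts,n_*$ count the neighbors of types $\ts$ and $*$. Up to a common term, the exponents of $M$ for the three types at $u$ are
\[ e_\tj=0,\qquad e_\ts=35-14d+2n_*,\qquad e_*=6d-23+2n_\ts . \]
The largest is $e_\ts$ if $d\le2$, and $e_*$ if $d\ge4$. If $d=3$, it is $e_*$ when $n_\ts=3$ and $e_\tj$ otherwise. In every case it exceeds the other two by at least $d/4$. For $t\ge J$, the other two types therefore have probability at most $(2m+3)t^{11d}M^{-d/4}\le\eta_1^d$, where $\eta_1\to0$ as $M\to\infty$. This proves the lemma for $d\ge4$, with $\xi(u)=*$.

Give every vertex a {\em predicted type}. A frozen vertex keeps its own type. A free vertex gets $\ts$ if its degree is at most $2$, and $*$ if its degree is at least $4$. A free vertex of degree $3$ gets $*$ if all its neighbors have predicted type $\ts$, and $\tj$ otherwise. Apply the estimate above to a vertex and, if it has degree $3$, to its free neighbors. It shows that each vertex has its predicted type with probability at least $1-4\eta_1$. If the predicted type of $u$ is $*$, we again take $\xi(u)=*$.

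{\em Colors.} Let $u$ have predicted type $\tj$ or $\ts$. Call an edge a {\em link} if its ends have predicted types $\tj$ and $\ts$. A free vertex lies on at most two links. So the free vertices that can be reached from $u$ along links, without passing a frozen vertex, form a path, the {\em run} of $u$. Let $\xi(u)$ have the predicted type of $u$. Give it color $i\ge1$ if the run has at most $5$ vertices and is linked to two frozen vertices of color $i$, and color $0$ otherwise. This rule only looks within distance $7$ of $u$.

Let $I$ be the part of the run within distance $5$ of $u$. It has at most $11$ vertices, each of degree at most $3$. With probability $1-O(\eta_1)$, all vertices in or adjacent to $I$ have their predicted types. Condition on this event and on all spins outside $I$. The factors $J$ change the weight of a coloring of $I$ by a factor of at most $J^{33}$. Apart from them, the weight is a product over the maximal intervals of constant nonzero color. An interval with $s$ vertices, linked to $a\in\{0,1,2\}$ vertices of its own color outside $I$, contributes
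\[ t^{-13s+11(s-1)+11a}=t^{11(a-1)-2s}. \]
Summed over the possible colors, this is at most $mt^{-13}=1/t$ for $a=0$, and at most $2/t^2$ for $a=1$. If $a=2$, the interval is all of $I$ and its color is determined. Its weight $t^{11-2|I|}$ is then at least $t$ if $|I|\le5$, and at most $1/t$ otherwise. The all-zero coloring has weight $1$. Finally, if $|I|\le5$ then $I$ is the whole run, so the outside vertices linked to it are frozen.

It follows that $x_u=\xi(u)$ except with probability $O(J^{33}/t+\eta_1)$. We can make this smaller than $\eta^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cubic}]
Choose $\eta$ so that $(2\eta^d)^{1/2}\le(\vartheta/d)^8$ for all $d\ge1$, and apply Lemma \ref{lem:local}. On a tree, let $\vec x,\vec x'$ be independent samples under $\sigma_\Lambda,\tau_\Lambda$. We may assume that $\ell=\dist(v,\Delta)\ge16$. We use the disagreement argument of van den Berg \cite{vdb93}. If the component of $v$ in $\{u:x_u\ne x'_u\}$ avoids $\Delta$, then exchanging $\vec x$ and $\vec x'$ on that component is a weight-preserving involution. So the two marginals at $v$ differ by at most the probability that the component meets $\Delta$.

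Put $n=\lfloor\ell/8\rfloor-1$. If the component meets $\Delta$, the samples disagree all along some path $v=v_0,\dots,v_{8n-1}$ of free vertices. Fix such a path and cut it into $n$ stretches of $8$ vertices. In the $j$th stretch pick a vertex $w_j$ of largest degree $d_j$. Each $w_j$ is at distance more than $7$ from $\Delta$, and from every other $w_i$ with $i\equiv j \pmod 2$. So $\xi(w_j)$ is the same for both samples, even after those $w_i$ are frozen. By successive conditioning, the samples disagree at all the $w_j$ of one parity with probability at most the product of the corresponding terms $2\eta^{d_j}$. Taking the geometric mean over the two parities, they disagree along the whole path with probability at most
\[ \prod_{j=1}^n(2\eta^{d_j})^{1/2}\le\vartheta^{8n}\prod_{i=0}^{8n-1}\frac1{\deg v_i}. \]
The last product sums to at most $1$ over all paths from $v$, by comparison with simple random walk. Since $8n\ge\ell-15$, the first assertion follows.

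Now consider $H^\sharp$. The predicted types are $\ts$ at degree $2$ and $\tj$ at degree $3$. For the types $(\tj,\ts,*)$, the exponents $\alpha+d\beta$ are $(0,7,-11)$ when $d=2$ and $(0,-7,-5)$ when $d=3$. Divide the weight by $M^7$ for each vertex of degree $2$. Move a factor $M^{-2}$ from each vertex of degree $3$ and type $\ts$ to its bridge. A vertex of the predicted type now has exponent $0$, and any other vertex has exponent at most $-5$. The edges of a hexagon add at most $4$ for each vertex of type $*$. So a hexagon containing a wrong type has negative total exponent. For large $t$ and then large $M$, the weight of a configuration is thus a product of hexagon weights and bridge weights with the following properties.
\begin{itemize}
\item[(H)] The {\em blank} state of a hexagon (predicted types, color $0$) has weight $1$. The $m$ {\em colored} states (predicted types, one common nonzero color) have total weight $m\,t^{-78}t^{66}=1$. All other states have total weight at most $J^{-3}$, by the estimate for $a=0$ in Lemma \ref{lem:local}.
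\item[(B)] A bridge has weight $J$ if its ends are $\tj_0$ and $\tj_i$ with $i\ge1$. It has weight $1$ for any other two spins of type $\tj$, and weight at most $1$ in all remaining cases.
\end{itemize}

Root $(\hat{\mathbb T}^2)^\sharp$ at a hexagon. Suppose that each of the $r\in\{2,3\}$ children of some hexagon is colored with probability at least $0.9$ in its own branch. Then in the branch of the parent, the blank state has weight at least $(0.9J)^r$. The colored states have total weight at most $(0.9+0.1J)^r\le(0.11J)^r$, and the others at most $J^{r-3}$. So the parent is blank with probability at least $0.9$. The same holds with ``blank'' and ``colored'' exchanged. Freeze all hexagons at depth $n$ or more to the blank state. The root is then blank with probability at least $0.9$ for even $n$, and colored with probability at least $0.9$ for odd $n$. Hence the Gibbs measure is not unique.
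\end{proof}

\subsection{On strong spatial mixing for all vertex potentials}\label{sse:fields}

For an interaction matrix $\Phi>0$ let
\[ \kappa=\max_{x,x',z,z'}\frac{\Phi(x,z)\Phi(x',z')}{\Phi(x,z')\Phi(x',z)},\qquad\rho=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}. \]
The number $\rho$ is Birkhoff's contraction coefficient \cite{bir57}. Li and Yang \cite{ly26} combined \eqref{eq:rec} with Birkhoff's inequality to prove exponential strong spatial mixing when $b\rho<1$. We follow their argument, and add the critical case and the converse. The critical case uses the nonlinear form of Birkhoff's inequality (compare \cite{cf23}), whose short proof we include.

\begin{theorem}\label{th:fields}
For $b\ge2$ and $\Phi>0$ the following are equivalent.
\begin{itemize}
\item[(a)] For every choice of potentials $(\phi_v)$, the tree $\Tb$ has strong spatial mixing.
\item[(b)] $b\rho\le1$.
\item[(c)] All graphs of maximum degree at most $b+1$, with all choices of potentials, have strong spatial mixing with a common rate.
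\end{itemize}
\end{theorem}

\begin{proof}
Clearly (c) implies (a). Assume (a), and let $x,x',z,z'$ attain $\kappa$; we may suppose $\kappa>1$. Rescaling its rows and columns turns the corresponding $2\times2$ submatrix into the Ising matrix at an inverse temperature $\beta$ with $\tanh\beta=\rho$. Support the potentials on $\{x,x'\}$ at even depths and on $\{z,z'\}$ at odd depths, and choose them to cancel the rescaling. This gives the Ising model without external field on $\Tb$, which has a unique Gibbs measure only if $b\tanh\beta\le1$ \cite[Chapter 12]{geo88}. So (b) holds.

Assume (b). We claim that functions $f,r$ on a finite probability space, with values in $[1,\kappa]$ and $[1,K]$ respectively, satisfy
\begin{equation}\label{eq:birk}
\log\frac{\E fr}{\E f\,\E r}\le2\log\frac{\sqrt{\kappa K}+1}{\sqrt\kappa+\sqrt K}=g(\log K),\qquad g(s):=4\artanh\Big(\rho\tanh\frac s4\Big).
\end{equation}
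The ratio on the left is monotone in each single value of $f$ or $r$. So we may assume that both take only their extreme values. Let $u=\Pr(f=\kappa)$ and $w=\Pr(r=K)$, where $u\le w$ by symmetry. The ratio is then at most
\[ 1+\frac{(\kappa-1)(K-1)\,u(1-w)}{(1-u+\kappa u)(1-w+Kw)} . \]
This increases with $u$, so take $u=w$. By Cauchy--Schwarz the denominator is at least $w(1-w)(\sqrt\kappa+\sqrt K)^2$, and \eqref{eq:birk} follows.

For laws $\nu,\nu'$ with the same support, their Hilbert distance is $\max\log(\nu'/\nu)-\min\log(\nu'/\nu)$. Let $D_\ell$ be the supremum of this distance between the two marginals at a free vertex $v$ of degree at most $b$. The supremum is over all graphs and potentials in (c), and all pairs of boundary conditions with $\dist(v,\Delta)\ge\ell$. From \eqref{eq:rec} we get $D_1\le b\log\kappa$.

Let $\ell\ge2$, and write $\nu_i,\nu_i'$ for the laws in \eqref{eq:rec} under the two boundary conditions. They coincide if $u_i$ is frozen. Otherwise their distance is at most $D_{\ell-1}$, since $u_i$ has degree at most $b$ once $v$ is deleted. The quotient of the two $i$th factors is $\E fr/(\E f\,\E r)$, where $f=\Phi(x,\cdot)/\Phi(x',\cdot)$, $r=\nu_i'/\nu_i$, and the measure is proportional to $\Phi(x',\cdot)\nu_i$. After rescaling $f$ and $r$, \eqref{eq:birk} gives $D_\ell\le b\,g(D_{\ell-1})$. The function $g$ is continuous and increasing, and strict convexity of $\artanh$ gives $b\,g(s)<s$ for $s>0$. Hence $D_\ell\to0$. At a vertex of degree $b+1$ the distance is at most $(b+1)g(D_{\ell-1})$, and (c) follows.
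\end{proof}

\section{Algorithmic implications}

The failure of correlation decay on one graph does not by itself exclude an efficient counting algorithm. We now exclude such algorithms for both of our examples. Let $\mc(H)$ be the size of a maximum cut of $H$. By \cite{bk99}, there is $\xi_0>0$ such that it is NP-hard to estimate $\mc(H)$ within $\xi_0r$ for cubic graphs $H$ on $r$ vertices.

\begin{theorem}\label{th:hard}
Unless $\mathrm{NP}=\mathrm{RP}$, in each of the following cases there is $c>0$ such that no randomized polynomial time algorithm approximates $Z_G$ within a factor $e^{c|V|}$:
\begin{itemize}
\item[(a)] the three-spin antiferromagnetic system of Remark \ref{rem:anti} with $b\ge6$ and $k=4$, on graphs of maximum degree $b+1$;
\item[(b)] the system of Section \ref{sse:cubic} with $J$ a large absolute constant, on graphs of maximum degree $3$.
\end{itemize}
\end{theorem}

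Part (a) encodes a cut in the phases of bipartite gadgets, an idea taken from \cite{sly10,ss14}. Here we need only that the gadgets magnetize, which the next two lemmas establish. Both concern the ferromagnetic sign.

\begin{lemma}\label{lem:mono}
On a finite graph, weight the spins by the potential in \eqref{eq:model} and by any collection of factors $1+a\,x_ux_w$ and $1+a\,x_u$, each with its own coefficient $a\in[0,1)$. Then $\E x_v$ is nondecreasing in every coefficient.
\end{lemma}

\begin{proof}
Write $x_u=n_us_u$, where a priori $n_u$ is Bernoulli$(p)$ and $s_u$ is a uniform sign. Let $\mathcal F(n)$ be the set of factors all of whose vertices have $n_u=1$. Given $n$, the signs form a ferromagnetic Ising model with the factors $\mathcal F(n)$. By the Griffiths inequalities \cite{ks68}, the expectation of any product of signs in such a model is nonnegative, and is nondecreasing in the couplings and fields.

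Let $W(\mathcal F)$ be the average over signs of the product of the factors in $\mathcal F$. Adding a factor multiplies $W$ by $1+a\omega$, where $\omega\ge0$ is an expectation of the kind just described and so increases with $\mathcal F$. Thus $W$ is increasing and log-supermodular. Also $\mathcal F(n\wedge n')=\mathcal F(n)\cap\mathcal F(n')$ and $\mathcal F(n\vee n')\supseteq\mathcal F(n)\cup\mathcal F(n')$. The law of $n$, which is the Bernoulli measure weighted by $W(\mathcal F(n))$, is therefore log-supermodular. By the FKG inequality \cite{fkg71}, increasing functions of $n$ are positively correlated.

Raising one coefficient from $a$ to $a'$ reweights the law of $n$ by $(1+a'\omega)/(1+a\omega)$, where $\omega=0$ if the factor is not in $\mathcal F(n)$. This is an increasing function of $n$, so the law of $n$ increases stochastically. The lemma follows because $\E[x_v\mid n]$ increases with $n$ and with $a$.
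\end{proof}

\begin{lemma}\label{lem:gadget}
Take the system constructed in Theorem \ref{th:three} with $k=4$. There are $c_0>0$, finite bipartite graphs $\Gamma_n$ of maximum degree $b+1$, and sets $T_n$ of vertices of degree $2$ on one side of $\Gamma_n$, with $|T_n|\to\infty$, such that the following holds. Fix $h\in(0,1)$ and insert the factor $1+hx_u$ at every $u\in T_n$. Then for all large $n$ we have $\E x_u\ge c_0$ for every $u\in T_n$.
\end{lemma}

\begin{proof}
The block map $f$ is nondecreasing by Lemma \ref{lem:mono}, and $f'(0)>1$. So $f(y)\ge\min(\lambda y,y_0)$ on $[0,\varepsilon]$, for some $\lambda>1$ and $y_0>0$. Fix $L\geq 2$ with $\theta^2\lambda^L\ge2$.

Let $H_n$ be finite bipartite $4(b-1)$-regular graphs with girth tending to infinity. Decompose $H_n$ into perfect matchings and group these into four classes of $b-1$. Replace each vertex by a $4$-cycle, and attach the edges of the $i$th class at position $i$ at both ends. The result is bipartite. Choose a maximal set of edges of $H_n$ at pairwise distance at least $L$, and subdivide each of the corresponding bridges twice. This is $\Gamma_n$. Let $T_n$ consist of the new vertices on one side.

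For a directed edge $e$ of $H_n$, keep only the blocks that can be reached from its tail in at most $t$ steps without crossing $e$. For fixed $t$ and large $n$ they form a tree of blocks. Let $a_t$ be the minimum, over $e$, of the message that this tree sends along $e$. We use Lemma \ref{lem:mono} for all the following comparisons. A block sends at least $f$ of its smallest incoming message. A subdivided bridge turns a message $y$ into one that is at least $\theta^2y$. Trace the smallest incoming message back for $L$ steps. The path meets at most one subdivided bridge, so
\[ a_{t+L}\ge\theta^2\min(\lambda^La_t,y_0)\ge\min(2a_t,\theta^2y_0). \]
By maximality there is a subdivided bridge within $4L$ steps behind each $e$. Keeping only a shortest path from its vertex in $T_n$ gives $a_{4L}\ge\theta^{25L}h$. Hence $a_t\ge\theta^2y_0$ for some $t=t(h)$ and all large $n$. Each $u\in T_n$ is adjacent to a block. Keeping only $u$ and the tree behind that block gives $\E x_u\ge pa_t\ge p\theta^2y_0=:c_0$.
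\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hard}]
Let $H$ be a cubic graph on $r$ vertices. For (b), properties (H) and (B) give
\[ J^{\mc(H)}\le M^{-21r}Z_{H^\sharp}\le(2+J^3\cdot J^{-3})^rJ^{\mc(H)} . \]
So an approximation of $Z_{H^\sharp}$ within $2^r$ determines $\mc(H)$ within $r\log6/\log J$. This is less than $\xi_0r$ for large $J$.

For (a), let $N=|T_n|$ and
\[ \Xi_n(h)=\frac1N\log\E\exp\Big(h\sum_{u\in T_n}x_u\Big), \]
where the expectation refers to \eqref{eq:model} on $\Gamma_n$. These functions are even, convex and $1$-Lipschitz, and they vanish at $0$. Pass to a subsequence along which they converge pointwise to some $\Xi$. For $0<h\le1/2$,
\[ \Xi_n(h)\ge\frac1N\log\E\prod_{u\in T_n}(1+hx_u)=\int_0^h\frac1N\sum_{u\in T_n}\E_s\frac{x_u}{1+sx_u}\,ds , \]
where $\E_s$ includes the factors $1+sx_u$. Since $x/(1+sx)\ge x-2s$, Lemma \ref{lem:gadget} and Fatou's lemma give $\Xi(h)\ge c_0h-h^2$. So the right derivative $\mu=\Xi'(0+)$ is positive.

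Take a copy of $\Gamma_n$ for each vertex of $H$. Order the set $T_n$ in each copy uniformly and independently at random, and let $\pi$ denote these orderings. Assign three consecutive groups of $N'=\lfloor N/3\rfloor$ vertices in each ordering to the three incident edges of $H$. For each edge of $H$, match its two groups in order, and join each matched pair by a new path of odd length $j$. Call the resulting graph $G$; it has maximum degree $b+1$.

Under the interaction $1-\varepsilon xy$, summing over the interior of a path leaves the factor $1-\delta x_ux_{u'}$ on its ends, where $\delta=\varepsilon\theta^{j-1}$. We take $j$ large, so that $\delta$ is small. In each copy of $\Gamma_n$, reverse the spins on the side not containing $T_n$. Then
\[ Y:=\log\frac{Z_G}{Z_{\Gamma_n}^r}=\log\E\prod_{uu'\text{ matched}}(1-\delta x_ux_{u'}), \]
where $\E$ is over $r$ independent copies of \eqref{eq:model} on $\Gamma_n$. Put
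\[ Q=\max_{z\in\{\pm1\}^{V(H)}}\Big(-\sum_{vw\in E(H)}z_vz_w\Big)=2\mc(H)-\frac{3r}2\ \ge0 . \]
We show that $\E_\pi Y$ is close to $\delta N'\mu^2Q$.

For the upper bound, fix the spins and let $m_v$ be the average spin on $T_n$ in the copy $v$. The sum of $x_ux_{u'}$ over matched pairs has mean $N'\sum_{vw}m_vm_w$ over $\pi$, and a transposition changes it by at most $4$. Expose the $Nr$ entries of $\pi$ one at a time and apply the Azuma--Hoeffding bound. With $1-a\le e^{-a}$ and Jensen's inequality, this gives
\[ \E_\pi Y\le8\delta^2Nr+\log\E\exp\Big(-\delta N'\sum_{vw}m_vm_w\Big). \]
Truncating each $m_v$ to $[-\mu,\mu]$ and using multilinearity shows that $-\sum_{vw}m_vm_w\le\mu^2Q+3\sum_v(|m_v|-\mu)_+$. The copies are independent, so
\[ \E_\pi Y\le\delta N'\mu^2Q+8\delta^2Nr+r\log\big(1+2e^{N(\Xi_n(\delta)-\mu\delta)}\big). \]

For the lower bound, let $z$ attain $Q$, and tilt the copy $v$ by $\exp(z_v\delta^2\sum_{u\in T_n}x_u)$. The tilt has relative entropy at most $\delta^2N$ per copy, and it gives $m_v$ the mean $z_v\Xi_n'(\delta^2)$. Apply Jensen's inequality under the tilted measure, use $\log(1-a)\ge-a-a^2$ for $|a|\le1/2$, and average over $\pi$. We obtain
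\[ \E_\pi Y\ge\delta N'\,\Xi_n'(\delta^2)^2\,Q-2\delta^2Nr . \]

By convexity $\liminf_n\Xi_n'(\delta^2)\ge\mu$. Also $\Xi(\delta)-\mu\delta=o(\delta)$ as $\delta\to0$. So we can fix $j$ and then $n$, independently of $H$, such that
\[ \Big|\frac{\E_\pi Y}{\delta N'\mu^2}-Q\Big|\le\xi_0r . \]
Now $Z_{\Gamma_n}$ is a constant, $G$ has $O(r)$ vertices, and $|Y|=O(r)$. Suppose $Z_G$ can be approximated within $e^{c|V|}$ for a small enough $c$. Averaging over a constant number of independent choices of $\pi$ then estimates $Q$ within $2\xi_0r$, with probability at least $2/3$. This estimates $\mc(H)$ within $\xi_0r$. Hence $\mathrm{NP}\subseteq\mathrm{BPP}$, and so $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\section{Remarks and conclusion}

\noindent{\em On small degrees and colorings:} Theorems \ref{th:three} and \ref{th:cubic}, together with the splitting of spins, give counterexamples for all but finitely many pairs $(q,D)$ with $q\ge3$ spins and maximum degree $D\ge3$. We have not decided the remaining pairs, in which $3\le D\le6$ and $q$ is below a large absolute constant. The construction \eqref{eq:model} does not reach them, since for $b\le5$ it would need $\varepsilon>1$. Our results also leave open the question raised by Sokal \cite{sok01} for proper colorings. They do show that a transfer from trees to graphs for colorings cannot rest on antiferromagnetism alone.

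\medskip

\noindent{\em Conclusion:} In the theorem of Nair and Tetali, very strong spatial mixing cannot be weakened to strong spatial mixing. This remains so if one restricts to three spins, to monotone or antiferromagnetic interactions, or to graphs of a fixed large girth, or if one assumes an arbitrarily fast exponential rate on all trees. For positive interactions, the regular tree is again the worst case once the vertex potentials are allowed to vary.

\end{document}
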